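# Universality limits at arbitrary scales, and a converse to the Freud–Levin theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eichinger, Lukić and Woracek characterized the scaling limits of Christoffel–Darboux kernels under two a priori assumptions. The scale must be regularly varying and, for limits along integer degrees, the orthogonal polynomials must grow subexponentially. We remove both assumptions. For continuous families, every limit of rank at least three, at any scale, is one of their kernels, and the scale is automatically regularly varying. Along integer degrees there is exactly one further family of such limits, the $q$-Bessel kernels, and we characterize when they occur. We also prove that clock spacing of zeros at a point implies sine kernel universality there. As an application we prove a conjecture of Eichinger, Lukić and Woracek on sparse Jacobi matrices.

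## 1. Introduction

### 1.1. Setting

We use the two settings of [ELW].

**(G)** $W(t,z)=(w_{ij}(t,z))$, $t_-\le t<t_+$, is a continuous $J$-decreasing family in the limit point case [ELW, Definition 1.10], with $W(t_-,\cdot)=I$. Its Weyl function is not identically $\infty$ and has measure $\mu$. The kernels are
$$K_t(z,w)=\frac{w_{22}(t,z)\overline{w_{21}(t,w)}-w_{21}(t,z)\overline{w_{22}(t,w)}}{z-\bar w}.$$
This covers canonical systems and half-line Schrödinger and Dirac operators.

**(OP)** $\mu$ is a measure on $\mathbb R$ with infinite support, finite moments and a determinate moment problem. Its orthonormal polynomials are $p_n$, and $K_n(z,w)=\sum_{k<n}p_k(z)\overline{p_k(w)}$. Linear interpolation in $n$ makes this a special case of (G).

Fix $\xi\in\mathbb R$. Given any positive numbers $\tau_t$, called the *scale*, put
$$\kappa_t=K_t(\xi,\xi),\qquad L_t(z,w)=\frac1{\kappa_t}K_t\Big(\xi+\frac z{\tau_t},\xi+\frac w{\tau_t}\Big).$$
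The index $n$ always runs over integers. Convergence of kernels and functions is locally uniform. The *rank* of a positive kernel $K$ is the dimension of its reproducing kernel space $\mathcal H(K)$. We write
$$(D_aK)(z,w)=K(az,aw),\qquad [F](z,w)=F(z)\overline{F(w)},\qquad S_s(z,w)=\frac{\sin\pi s(z-\bar w)}{\pi(z-\bar w)}.$$
Let $\mu_r(E)=\mu(\xi+E/r)$. The *tangent measures* of $\mu$ at $\xi$ are the nonzero vague limits of $c_j\mu_{r_j}$ with $c_j>0$ and $r_j\to\infty$. Uniqueness of a tangent measure is meant up to a constant factor.

### 1.2. Previous results

The main theorem of [ELW] is the following.

**Theorem ELW** [ELW, Theorem 1.11]. *In setting (G) the following are equivalent.*

**(R)** *There are $g$, regularly varying of index $\beta>0$, and $\sigma_\pm\ge0$, not both zero, with $g(r)\mu_r((-1,0))\to\sigma_-$ and $g(r)\mu_r([0,1))\to\sigma_+$ as $r\to\infty$.*

**(T)** *$\mu$ has a unique tangent measure at $\xi$, and it is not $\delta_0$.*

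**(U)** *$L_t\to K\not\equiv1$ for a scale $\tau_t=h(\kappa_t)$, where $h$ is regularly varying of positive index.*

*In this case $h$ is an asymptotic inverse of $g$, and $K$ is the confluent hypergeometric kernel $K_{\sigma_-,\sigma_+,\beta}$ of* [ELW, Definition 1.5].

These kernels have infinite rank. In setting (OP), the conditions are also equivalent to (U) along the integers *together with*
$$\kappa_{n+1}/\kappa_n\to1. \tag{1.1}$$
The limit is $S_1$, with $h$ of index one, exactly when the tangent measure is Lebesgue measure [ELW, Theorems 1.6 and 1.3].

More recently, Eichinger, Kheifets, Lukić and Yuditskii [EKLY] showed that log-periodic behaviour of the Weyl function produces limit cycles of kernels. Eichinger, Lukić and Young [ELY] treated truncations with two moving endpoints. To my knowledge, Theorem ELW remains the strongest necessary and sufficient condition for convergence of $L_t$.

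Label the zeros of $p_n$ so that $\dots<\xi_0^{(n)}\le\xi<\xi_1^{(n)}<\cdots$. *Clock behaviour* at a scale $\tau_n\to\infty$ means
$$\tau_n\big(\xi^{(n)}_{j+1}-\xi^{(n)}_j\big)\to1\quad\text{for every }j\in\mathbb Z. \tag{1.2}$$
The Freud–Levin theorem says that $L_n\to S_1$ implies (1.2); see [LL1] and [ELW, Theorem 10.1]. Levin and Lubinsky [LL2] obtained converse statements in terms of zeros of quasi-orthogonal polynomials, for measures assumed to be absolutely continuous near the point; see also [Lu, §3].

### 1.3. New results

**Theorem 1.** *In setting (G), let the scale be arbitrary, and suppose $L_t\to K\not\equiv1$ as $t\to t_+$. Then exactly one of the following holds.*

* **(a)** *(R) and (T) hold, $K=K_{\sigma_-,\sigma_+,\beta}$, and $\tau_t\sim h(\kappa_t)$ with $h$ regularly varying of index $1/\beta$.*
* **(b)** *$K(z,w)=1+cz\bar w$ with $c>0$.*
* **(c)** *$K=[F]$ with $F$ real entire. If $\tau_t\to\infty$, then $K=[e^{c_1z-c_2z^2}]$ with $c_1\in\mathbb R$ and $c_2\ge0$.*

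*Hence (T) holds if and only if some scale gives a limit of rank at least three. "Three" cannot be replaced by "two".*

Along the integers a new class appears. For $\rho,q\in(0,1)$, with $(x;q)_j=\prod_{i=0}^{j-1}(1-xq^i)$, define
$$\Phi(z)=\sum_{j\ge0}\frac{(-1)^jq^{j(j-1)/2}}{(q;q)_j(\rho;q)_j}z^j,\qquad Q^{\rho,q}=(1-\rho)\sum_{k\ge0}\rho^k\,[\Phi(q^k\,\cdot)],\qquad \nu^{\rho,q}=\sum_{j\in\mathbb Z}\rho^j\delta_{q^j}.$$
Here $\Phi$ is the Hahn–Exton $q$-Bessel function. Koornwinder and Swarttouw [KS] obtained it as a limit of little $q$-Jacobi polynomials.

**Theorem 2.** *Consider setting (OP).*

**(i)** *Let the scale be arbitrary, and suppose $L_n\to K$ with $K$ of rank at least three. Then either (1.1) and alternative (a) hold, or $K=D_\lambda Q^{\rho,q}$ for some $\rho,q\in(0,1)$ and real $\lambda\ne0$.*

**(ii)** *Fix $\rho,q\in(0,1)$ and a sign $\pm$. Some scale gives $L_n\to D_{\pm1}Q^{\rho,q}$ if and only if both of the following hold.*

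* **(Q1)** *There are $r_l,g_l>0$ with $r_l/r_{l+1}\to q$ and $g_l\mu_{\pm r_l}\to\nu^{\rho,q}$ vaguely.*
* **(Q2)** *Every limit point in $(0,\infty)$ of $\kappa_m/\kappa_n$, as $m,n\to\infty$, is an integer power of $\rho$.*

*All parameters $\rho,q$ occur.*

In the bulk, convergence of the kernels need not be assumed at all.

**Theorem 3** (converse of the Freud–Levin theorem). *In setting (OP), let $\tau_n\to\infty$. Then (1.2) holds if and only if $L_n\to S_1$ at the same scale. Moreover, the following are equivalent:*

1. *clock behaviour holds at $\xi$ for some scale $\tau_n\to\infty$;*
2. *$L_n\to S_1$ for some scale;*
3. *Lebesgue measure is the unique tangent measure of $\mu$ at $\xi$.*

**Corollary 4.** *Suppose the Jacobi parameters of $\mu$ satisfy*
$$\sum_{k\le n}k\,(|a_k-1|+|b_k|)=o(n). \tag{1.3}$$
*Then at every $\xi\in(-2,2)$ the unique tangent measure is Lebesgue measure, and $L_n\to S_1$ with $\tau_n=n/(\pi\sqrt{4-\xi^2})$.*

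Condition (1.3) holds if $|a_k-1|+|b_k|$ tends to zero and is supported on a sequence with $N_{j+1}/N_j\to\infty$. So Corollary 4 proves [ELW, Conjecture 9.5]. Breuer [Br] proved sine kernel asymptotics for sufficiently sparse, recursively chosen sequences.

Our proofs use Theorem ELW and the chain theory of [ELW]. The proofs of Theorems 1 and 2 borrow the convergence-of-types idea from the theory of stable and semistable laws. We do not characterize the measures that give limits of rank one or two.

## 2. Tools

From now on $\xi=0$, unless another point is specified.

### 2.1. De Branges kernels and chains

For a row $Y=(A,B)$ of real entire functions put
$$K_Y(z,w)=\frac{B(z)A(\bar w)-A(z)B(\bar w)}{z-\bar w}.$$
If $K_Y(z,z)>0$ for nonreal $z$, then $K=K_Y$ is a positive kernel, called a *de Branges kernel*. It determines $Y$ up to right multiplication by $SL(2,\mathbb R)$, so the plane $\mathcal A(K)=\operatorname{span}_{\mathbb R}\{A,B\}$ is well defined. Nonzero elements of $\mathcal A(K)$ have only real zeros. The ratio of two independent elements is, up to sign, a nonconstant Herglotz function. For real $y$, the function $(z-y)K(z,y)$ lies in $\mathcal A(K)$.

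Write $M\le K$ if $K-M$ is a positive kernel. Let $K^\flat$ be the kernel of the closure of $\{F\in\mathcal H(K):zF\in\mathcal H(K)\}$. This closure has codimension at most one. An inclusion of $\mathcal H(M)$ is *almost isometric* if it is contractive, and isometric on $\mathcal H(M^\flat)$.

The *chain* $\mathscr C(K)$ consists of $0$ and all de Branges kernels $M$ such that $\mathcal H(M)$ is almost isometrically contained in $\mathcal H(K)$ and has the same common real zeros, with multiplicity. In particular, if $K(0,0)>0$, then $M(0,0)>0$ for all nonzero $M\in\mathscr C(K)$.

A *gauge* is a real entire function without zeros. Forming chains commutes with $K\mapsto cD_aK$ for $c,a>0$, and with $K\mapsto[\Gamma]K$ for a gauge $\Gamma$.

A canonical system is an equation
$$\partial_tY=-zYH(t)J,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}, \tag{2.1}$$
with $H\ge0$ real and locally integrable. Its solutions satisfy $\partial_tK_{Y(t)}(z,w)=Y(t,z)H(t)Y(t,w)^*$.

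We say that chains $\mathscr C_j$ *converge* to $\mathscr C$ if every member of $\mathscr C$ is a limit of members $M_j\in\mathscr C_j$, and every subsequential limit of such members lies in $\mathscr C$. We use four facts from [ELW], which build on de Branges' theory [dB].

**(F1)** A nonzero limit $K$ of de Branges kernels $K_j$ is a de Branges kernel, and the rows can be chosen with $Y_j\to Y$. Hence limits of elements of $\mathcal A(K_j)$ lie in $\mathcal A(K)$. [ELW, Theorem 2.9 and the remark after it.]

**(F2)** $\mathscr C(K)$ is a compact arc from $0$ to $K$, ordered by $\le$, and it contains $K^\flat$. For nonzero $M\in\mathscr C(K)$, the chain $\mathscr C(M)$ is the subarc from $0$ to $M$. If $Y$ solves (2.1) and $K_{Y(s)}$ is a de Branges kernel, then $K_{Y(s)}\in\mathscr C(K_{Y(t)})$ for $t\ge s$. [ELW, Theorem 3.2, Corollary 3.9, Proposition 4.4.]

For example, $H=\pi I$ gives $\mathscr C(S_s)=\{S_{s'}:0\le s'\le s\}$.

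**(F3)** If de Branges kernels $K_j$ converge to $K\ne0$, then $\mathscr C(K_j)\to\mathscr C(K)$ [ELW, Corollary 4.18]. Every sequence $M_j\in\mathscr C(K_j)$ is precompact, by Montel's theorem.

**(F4)** Let $\sigma$ be a measure with $\int(1+x^2)^{-d}d\sigma<\infty$ for some $d$. There is a unique unbounded chain $\mathscr C(\sigma)$, in the sense of [ELW, Definition 4.1], whose nonzero spaces have no common real zeros, consist of functions of bounded type in both half-planes, and lie almost isometrically in $L^2(\sigma)$. If $\mathscr C(\sigma_j)\to\mathscr C(\sigma)$, then $\sigma_j\to\sigma$ vaguely. The converse holds if $\sup_j\int(1+x^2)^{-d}d\sigma_j<\infty$ for some $d$. [ELW, Proposition 5.3, Theorem 5.5.]

In setting (G), after a continuous nondecreasing change of parameter, $K_t=K_{Y(t)}$, where $Y$ solves (2.1) with initial value $(1,0)$. The entries of $Y$ have exponential type. Moreover, $\mathscr C(K_t)=\{K_s:s\le t\}$ and $K_t(i,i)\to\infty$ [ELW, §2.3, Example 4.3, proof of Theorem 1.11].

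In setting (OP), $H=v_kv_k^T$ on $[k,k+1)$. Here $v_k=(p_k(0),\tilde p_k(0))^T$, and $\tilde p_k$ is the polynomial of the second kind. We have
$$Y(t,z)v_k=p_k(z)\quad(k\le t\le k+1),\qquad \sum_k|v_k|^2=\infty. \tag{2.2}$$
The second statement is determinacy. Also $\mathscr C(g\mu_r)=\{g^{-1}D_{1/r}K_t:t\ge0\}$ for constants $g,r>0$.

### 2.2. Three lemmas

**Lemma 5** (convergence of types). *Let $M_j\to K\not\equiv1$ with $M_j(0,0)=1$. Suppose $c_jD_{a_j}M_j\to M$, where $c_j,a_j>0$ and $M(0,0)>0$. Then $c_j\to c>0$, $a_j\to a\in[0,\infty)$, and $M=cD_aK$.*

*Proof.* Evaluation at $(0,0)$ gives convergence of $c_j$. Some Taylor coefficient of $K$ of total degree $d\ge1$ is nonzero. That coefficient gives convergence of $c_ja_j^d$. ∎

The same coefficient shows that $(c,a)\mapsto cD_aK$ is a homeomorphism of $(0,\infty)^2$ onto its image.

**Lemma 6.** *A de Branges kernel with $K(z,0)\equiv1$ equals $1+cz\bar w$ for some $c\ge0$.*

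*Proof.* Normalize $Y(0)=(1,0)$. Then $B(z)=zK(z,0)=z$. The Herglotz function $-A/B$ is real and meromorphic, with its only pole at $0$. So it equals $-1/z+b+cz$ with $b\in\mathbb R$ and $c\ge0$. Substitute $A=1-bz-cz^2$ into $K_Y$. ∎

Put $e_\theta=(\cos\theta,\sin\theta)^T$.

**Lemma 7** (Sturm comparison). *In setting (G), suppose $K_s\ne0$ and $K_s(x,y)=0$ for real $x<y$. Then, for $t\ge s$, every element of $\mathcal A(K_t)$ has a zero in $[x,y]$.*

*Proof.* For real $\lambda$ write $Y(t,\lambda)=|Y|e_\theta^T$ with $\theta(t,\lambda)$ continuous. Then
$$\partial_\lambda\theta=K_t(\lambda,\lambda)/|Y|^2,\qquad \partial_t\theta=\lambda\,e_\theta^THe_\theta .$$
The vectors $Y(s,x)$ and $Y(s,y)$ are parallel, and $\theta(s,\cdot)$ is strictly increasing. So $\theta(s,y)\ge\theta(s,x)+\pi$. The right side of the second equation is $\pi$-periodic in $\theta$ and nondecreasing in $\lambda$. By ODE comparison, the inequality persists for $t\ge s$. Hence $Y(t,\cdot)v$ vanishes in $[x,y]$ for each $v\in\mathbb R^2$. ∎

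## 3. Proof of Theorem 1

By (F1), $K$ is a de Branges kernel, and $K(0,0)=1$.

Let $k\ne0$ be a Taylor coefficient of $K$ of degree $d\ge1$, and let $k_t$ be the corresponding coefficient of $K_t$. Then $\tau_t\sim|k_t/(k\kappa_t)|^{1/d}$. We may therefore assume that $\tau_t$ is continuous for $t$ near $t_+$.

Since $\kappa_tL_t(i\tau_t,i\tau_t)=K_t(i,i)\to\infty$, we also have
$$\kappa_t\text{ bounded}\ \Longrightarrow\ \tau_t\to\infty. \tag{3.1}$$

**Step 1: every nonconstant $M\in\mathscr C(K)$ is a rescaling of $K$.** Take $t_j\to t_+$. By (F3) there are $s_j\le t_j$ with
$$\kappa_{t_j}^{-1}D_{1/\tau_{t_j}}K_{s_j}=\frac{\kappa_{s_j}}{\kappa_{t_j}}D_{\tau_{s_j}/\tau_{t_j}}L_{s_j}\longrightarrow M. \tag{3.2}$$
Suppose a subsequence of $s_j$ stays away from $t_+$. Since $M(0,0)>0$, the function $\kappa_t$ is then bounded. By (3.1), $M$ is constant, a contradiction. So $s_j\to t_+$, and Lemma 5 gives $M=cD_aK$ with $c,a>0$.

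**Step 2: these rescalings form a one-parameter semigroup.** The multiplicative group $(0,\infty)^2$ acts by $(c,a)K=cD_aK$. Let
$$\mathcal P=\{\gamma:\gamma K\in\mathscr C(K)\}.$$
This set is closed. Since $\mathscr C(\gamma K)=\gamma\mathscr C(K)$, (F2) shows that $\mathcal P$ is a semigroup. It also shows that, for $\gamma,\gamma'\in\mathcal P$, one of $\gamma/\gamma'$ and $\gamma'/\gamma$ lies in $\mathcal P$. Hence $\mathcal G=\mathcal P\cup\mathcal P^{-1}$ is a closed subgroup. Antisymmetry of $\le$ gives $\mathcal P\cap\mathcal P^{-1}=\{(1,1)\}$.

The constant members of $\mathscr C(K)$ form a closed initial part of the arc, which does not contain $K$. By Step 1, $\mathcal P$ is therefore homeomorphic to a half-open interval. So $\mathcal G$ is a nontrivial closed connected subgroup of $(0,\infty)^2\cong\mathbb R^2$, and removing the identity disconnects it. It must be a line, and
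$$\mathcal P=\{(c^u,a^u):u\ge0\}\quad\text{for some }(c,a)\ne(1,1).$$
Put $M=cD_aK$. Since $M\le K$, we have $c\le1$.

**Step 3: three cases.**

*Case $c=1$.* The positive kernel $K-M$ vanishes at $(0,0)$. By Cauchy–Schwarz, $K(z,0)=K(az,0)$. Since $a\ne1$, this gives $K(z,0)\equiv1$. Lemma 6 yields (b).

*Case $c<1$, $a\ge1$.* We claim that $\mathcal H(M)=\mathcal H(K)$ as sets. This is clear if $a=1$. If $a>1$, the inequalities $K(a^kz,a^kz)\le c^{-k}K(z,z)$ show that $\mathcal H(K)$ consists of polynomials of bounded degree. Its subspace $\mathcal H(M)$ has the same finite dimension, which proves the claim.

Since the inclusion is almost isometric, it follows that $K^\flat=M^\flat=cD_aK^\flat$. Thus $K^\flat(0,0)=0$, and so $K^\flat=0$. Hence $K$ has rank one, and $K=[F]$ with $F=K(\cdot,0)$.

*Case $c<1$, $a<1$.* Put $\beta=\log c/\log a>0$. The nonconstant members of $\mathscr C(K)$ are $x^\beta D_xK$ for $0<x\le1$. They tend to $0$ as $x\to0$, so
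$$\mathscr C(K)=\{x^\beta D_xK:0\le x\le1\}. \tag{3.3}$$
If $\kappa_t$ were bounded, fix $s$ with $\kappa_s>0$. By (3.1), $\kappa_t^{-1}D_{1/\tau_t}K_s$ would tend to a nonzero constant. This contradicts (F3) and (3.3). So $\kappa_t\to\infty$.

Now let $s_j\le t_j$ tend to $t_+$, with $\kappa_{s_j}/\kappa_{t_j}\to y\in(0,1]$. By (F3) and (3.3), the kernels in (3.2) converge to $yD_{y^{1/\beta}}K$. Lemma 5 gives
$$\tau_{s_j}/\tau_{t_j}\to y^{1/\beta}. \tag{3.4}$$
For large $r$ define $h(r)=\tau_{t(r)}$, where $t(r)=\min\{t:\kappa_t=r\}$. This function is measurable. By (3.4), it is regularly varying of index $1/\beta$, and $\tau_t\sim h(\kappa_t)$. So (U) holds, and Theorem ELW gives (a).

The three alternatives are exclusive, because their ranks are $\infty$, $2$ and $1$.

**Step 4: the form of $F$ in (c) when $\tau_t\to\infty$.** Each $L_t(\cdot,0)$ is real, has exponential type and has only real zeros. So $F$ belongs to the Laguerre–Pólya class. The zero-free members of this class with $F(0)=1$ are $e^{c_1z-c_2z^2}$ with $c_1\in\mathbb R$, $c_2\ge0$. It remains to exclude zeros.

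Suppose $F(x)=0$, so that $x$ is real and nonzero. Fix $\lambda>1$, $0<\varepsilon<|x|$, and $y\in(x,x+\varepsilon)$ with $F(y)\neq0$. Since $L_t(\cdot,y)\to F(y)F$, the function $L_t(\cdot,y)$ eventually has a real zero, different from $y$, within $\varepsilon$ of $x$. Choose $t'>t$ with $\tau_{t'}=\lambda\tau_t$. Lemma 7, applied to $zK_{t'}(z,0)$, shows that $L_{t'}(\cdot,0)$ has a zero within $\lambda\varepsilon$ of $\lambda x$.

Let $t\to t_+$ and then $\varepsilon\to0$. We get $F(\lambda x)=0$ for all $\lambda>1$, which is impossible.

**Step 5: sharpness.** Let $K_n^0$ be the kernels of the arcsine probability measure on $[-1,1]$. Then $\kappa^0_n\sim n$, and
$$f_n:=D_{1/n}K_n^0/\kappa_n^0\to\frac{\sin(z-\bar w)}{z-\bar w}.$$
Add a unit mass at $0$, so that (T) fails. The new kernels are $K_n=K_n^0-[K_n^0(\cdot,0)]/(1+\kappa_n^0)$. Equivalently,
$$D_{1/n}K_n=\kappa_n^0\big(f_n-[f_n(\cdot,0)]\big)+\frac{\kappa_n^0}{1+\kappa_n^0}[f_n(\cdot,0)].$$
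The difference in parentheses is $z\bar w$ times a convergent sequence of entire functions whose values at $(0,0)$ tend to $1/3$. So the scale $n^{3/2}$ gives the limit $1+z\bar w/3$. The same holds for the interpolated kernels. ∎

## 4. Proof of Theorem 2

### 4.1. Part (i)

Put $f_n=\kappa_n^{-1/2}p_{n-1}(\cdot/\tau_n)$. Then
$$L_n^-:=L_n-[f_n]=\frac{\kappa_{n-1}}{\kappa_n}D_{\tau_{n-1}/\tau_n}L_{n-1}\in\mathscr C(L_n).$$
The family $(f_n)$ is normal, because $|f_n(z)|^2\le L_n(z,z)$.

Suppose $f_n\to0$. Then (1.1) holds, and the interpolated kernels converge to $K$ at the scale $\tau_{\lceil t\rceil}$. Theorem 1 gives (a).

Otherwise $f_n\to P\ne0$ along a subsequence. Then $L_n^-\to K-[P]$, a member of $\mathscr C(K)$ of rank at least two. By Lemma 5,
$$K=\rho D_qK+[P]\qquad\text{for some }0<\rho\le1,\ q>0. \tag{4.1}$$
By (2.2), $f_n\in\mathcal A(L_n)\cap\mathcal A(L_n^-)$. By (F1), $P\in\mathcal A(K)\cap\mathcal A(D_qK)$. So both $P(z)$ and $P(z/q)$ lie in $\mathcal A(K)$.

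These two functions are independent. First, $q\ne1$, since otherwise $[P]=(1-\rho)K$. Dependence would then force $P$ to be a monomial, say of degree $j$. Let $(k_{il})$ be the positive semidefinite matrix of Taylor coefficients of $K$. By (4.1), $k_{ii}(1-\rho q^{2i})=0$ for $i\ne j$. At most two diagonal entries could be nonzero, so $K$ would have rank at most two.

Therefore, for some real $\alpha\ne0$,
$$(z-w)K(z,\bar w)=\alpha q\big(P(z/q)P(w)-P(z)P(w/q)\big). \tag{4.2}$$
Put $R(z)=zP(z)-\alpha\big(qP(z/q)+\rho P(qz)\big)$. Substituting (4.2) into (4.1) gives $R(z)P(w)=P(z)R(w)$. So $R$ is a constant multiple of $P$. Comparing degrees shows that $P$ is not a polynomial.

By (4.1), $|P(q^kz)|^2\le\rho^{-k}K(z,z)$ for $k\ge0$. If $q>1$, this would make $P$ a polynomial. Hence $q<1$.

If $\rho=1$, then $P(0)=0$ and $K(z,0)=K(qz,0)$. This gives $K(z,0)\equiv1$, contrary to Lemma 6 and the rank assumption. Hence $\rho<1$ and $P(0)^2=1-\rho$.

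Evaluating $R/P$ at $0$ now gives
$$zP(z)=\alpha\big(qP(z/q)+\rho P(qz)-(q+\rho)P(z)\big). \tag{4.3}$$
For $P=\sum\gamma_jz^j$ this reads
$$\gamma_{j-1}=\alpha q^{1-j}(1-q^j)(1-\rho q^{j-1})\gamma_j .$$
So $P(z)=\pm\sqrt{1-\rho}\,\Phi(-z/\alpha)$. Iterating (4.1) gives $K=D_{-1/\alpha}Q^{\rho,q}$. ∎

### 4.2. The chain of $Q=Q^{\rho,q}$

Let $P=\sqrt{1-\rho}\,\Phi$. It satisfies (4.3) with $\alpha=-1$. So the function $K$ defined by (4.2) satisfies (4.1), and iteration shows that $K=Q$. The series for $Q$ shows that $Q(z,z)>0$ for all $z$. Hence $Q$ is a de Branges kernel, with $\mathcal A(Q)=\operatorname{span}\{P,P(\cdot/q)\}$.

For $k\in\mathbb Z$ and $0\le u\le1$ put
$$P_k=\rho^{-k/2}P(q^{-k}\cdot),\qquad Q_{k+u}=\sum_{l\le k}[P_l]+u[P_{k+1}].$$
Then $Q_0=Q$ and $Q_{s-1}=\rho D_qQ_s$. The map $s\mapsto Q_s(0,0)$ is an increasing bijection from $\mathbb R$ to $(0,\infty)$.

Since $P_{k+1}\in\mathcal A(Q_k)$, the passage from $Q_k$ to $Q_{k+1}$ solves (2.1) with a constant $H$ of rank one. Also $Q_s\to0$ as $s\to-\infty$. By (F2),
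$$\mathscr C(Q_s)=\{0\}\cup\{Q_{s'}:s'\le s\}.$$

The $q$-Hankel orthogonality relation [KS, (2.11)] states that
$$\frac{(\rho;q)_\infty^2}{(q;q)_\infty^2}\sum_{k\in\mathbb Z}\rho^{k+(m+n)/2}\,\Phi(q^{m+k+1})\Phi(q^{n+k+1})=\delta_{mn}\qquad(m,n\in\mathbb Z).$$
So the $P_k$ are orthonormal in $L^2(\nu)$, for a suitable positive multiple $\nu$ of $\nu^{\rho,q}$. Hence each $\mathcal H(Q_k)$ lies isometrically in $L^2(\nu)$. Its elements have order zero by (4.2), so they are of bounded type in both half-planes. By (F4),
$$\mathscr C(\nu)=\{0\}\cup\{Q_s:s\in\mathbb R\}.$$
Finally, independence of the $P_k$ gives
$$\operatorname{rank}(Q_s-Q_{s-1})\le1\iff s\in\mathbb Z. \tag{4.4}$$
If $Q_s=cD_aQ$, then $Q_s-Q_{s-1}=cD_a[P]$. So $Q_s$ is a rescaling of $Q$ only for integer $s$.

### 4.3. Part (ii)

By reflection, take the sign $+$. By rescaling $g_l$, replace $\nu^{\rho,q}$ by $\nu$ in (Q1).

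**Necessity.** Suppose $L_n\to Q$. Let $m_j\le n_j$ tend to infinity, with $\kappa_{m_j}/\kappa_{n_j}\to c>0$. By (F3) and Lemma 5, each limit point of $\kappa_{n_j}^{-1}D_{1/\tau_{n_j}}K_{m_j}$ is a member of $\mathscr C(Q)$ of the form $cD_aQ$. By §4.2, for some integer $k\ge0$,
$$c=\rho^k,\qquad \tau_{m_j}/\tau_{n_j}\to q^k. \tag{4.5}$$
This proves (Q2).

Limit points of $L_n^-$ differ from $Q$ by rank at most one. So the limit points of $\kappa_{n-1}/\kappa_n$ lie in $\{1,\rho\}$. The value $\rho$ occurs. Otherwise $f_n\to0$, and the proof of Theorem 1 would give (3.3) for $Q$, contrary to §4.2. In particular, $\kappa_n\to\infty$.

For $k\ge1$ let $N=N_k(n)$ be the first index with $\kappa_N\ge\rho^{1/2-k}\kappa_n$. The limit points of $\kappa_n/\kappa_N$ lie in $[\rho^{k+1/2},\rho^{k-1/2}]$. By (4.5), $\kappa_n/\kappa_N\to\rho^k$ and $\tau_n/\tau_N\to q^k$. Hence
$$\kappa_n^{-1}D_{1/\tau_n}K_{N_k(n)}\to Q_k .$$
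Apply (F3) for every $k$. Since $Q_k(0,0)\to\infty$, we obtain $\mathscr C(\kappa_n\mu_{\tau_n})\to\mathscr C(\nu)$. By (F4), $\kappa_n\mu_{\tau_n}\to\nu$. So (Q1) holds with $r_l=\tau_{n_l}$ and $g_l=\kappa_{n_l}$, where $n_{l+1}=N_1(n_l)$.

**Sufficiency.** Put $\sigma_l=g_l\mu_{r_l}$. Since $\nu(E/q)=\nu(E)/\rho$, (Q1) gives $g_l/g_{l+1}\to\rho$. After dropping finitely many terms, we may assume that
$$1<r_{l+1}/r_l\le C,\qquad g_{l+1}/g_l\le(r_{l+1}/r_l)^d\qquad(l\ge0)$$
for some constants $C,d$. For $1\le x\le r_l/r_0$, let $i$ be the largest index with $r_i\le r_l/x$. Then
$$\sigma_l([-x,x])\le(g_l/g_i)\,\sigma_i([-1,1])\le C'x^d.$$
For $x>r_l/r_0$, a bound of the same form follows from $\sigma_l(\mathbb R)=g_l\mu(\mathbb R)$. So (F4) gives $\mathscr C(\sigma_l)\to\mathscr C(\nu)$.

In particular, $\kappa_n\to\infty$. Moreover, whenever $l_j\to\infty$,
$$\kappa_{t_j}/g_{l_j}\to Q_s(0,0)\quad\Longrightarrow\quad g_{l_j}^{-1}D_{1/r_{l_j}}K_{t_j}\to Q_s. \tag{4.6}$$
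Indeed, these kernels are eventually dominated by approximants of $Q_{s+1}$, so they are precompact. Their limit points lie in $\mathscr C(\nu)$ and are determined by the value at $(0,0)$.

Let $l(n)$ minimize $|\log(\kappa_n/g_l)|$. Consider a subsequence along which
$$\kappa_n/g_{l(n)}\to Q_s(0,0)\in[\rho^{1/2},\rho^{-1/2}].$$
Let $N$ be the first index with $\kappa_N\ge\rho^{-1/2}\kappa_n$. By (Q2), $\kappa_{N-1}/\kappa_n\to1$ and $\liminf\kappa_N/\kappa_n\ge1/\rho$. So there are $t_n\in[N-1,N]$ with $\kappa_{t_n}/\kappa_n\to1/\rho$.

By (4.6), the rescaled differences $K_{t_n}-K_{N-1}$ converge to $Q_{s+1}-Q_s$. They have rank at most one. By (4.4), $s$ is an integer, and so $s=0$. Thus $\kappa_n/g_{l(n)}\to1$ along the whole sequence. By (4.6), $L_n\to Q$ with $\tau_n=r_{l(n)}$.

**Existence.** The measure $\mu=\sum_{j\ge0}\rho^j\delta_{q^j}$ satisfies (Q1). Its polynomials are little $q$-Jacobi polynomials, and [KS, (3.1)] gives
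$$p_n(0)^2=\rho^{-n}(1-\rho q^{2n})\,(\rho;q)_n^2/(q;q)_n^2 .$$
So $\kappa_n/\kappa_{n+1}\to\rho$, and (Q2) holds. ∎

## 5. Proof of Theorem 3

Assume (1.2). We first show that the kernels converge to $S_1$ up to a gauge (Steps 1–3). We then show that the gauge is asymptotically constant (Step 4).

We use two classical facts; see [dB] and [Re].

* *Krein's theorem.* A real entire function $f$ of bounded type in $\mathbb C_+$ has exponential type, and $\int\log^+|f(x)|\,(1+x^2)^{-1}dx<\infty$. Hence, if it has no zeros, it is constant.
* *The Krein–de Branges formula.* The transfer matrix of (2.1) over a compact interval has entries of bounded type in $\mathbb C_+$. Its exponential type is $\int\sqrt{\det H}$.

Let $V_s=\operatorname{span}_{\mathbb R}\{\cos\pi sz,\sin\pi sz\}$ for $s>0$. A de Branges kernel $M$ has $\mathcal A(M)=V_s$ exactly when it is a positive multiple of $S_s$.

By (1.2), every subsequence has a further subsequence along which the zeros of $p_n(\cdot/\tau_n)$ converge, with multiplicity, to a translate of $\mathbb Z$.

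If $N\ge n-1$ and $N\neq n$, then $p_N$ has a zero strictly between any two zeros of $p_n$ [Sz, Theorems 3.3.2 and 3.3.3]. For fixed $R$ and large $n$, the interval $[0,R/\tau_n]$ contains at least $R-2$ zeros of $p_n$. If $\tau_N\le c\tau_n$, it contains at most $cR+2$ zeros of $p_N$. Taking $R$ large excludes every fixed $c<1$. Therefore
$$\tau_{n+1}/\tau_n\to1,\qquad \liminf_{n\to\infty}\ \inf_{N\ge n}\tau_N/\tau_n\ge1. \tag{5.1}$$

### Step 1: normalization

Take $n_j\to\infty$ such that the zeros of $p_{n_j}(\cdot/\tau_{n_j})$ converge to $\phi+\mathbb Z$. There are gauges $\Gamma_j$ with
$$A_j(z):=\Gamma_j(z)\,p_{n_j}(z/\tau_{n_j})\to\sin\pi(z-\phi).$$

To see this, fix a disc $|z|<R$ with no zero of the sine on its boundary. Let $\Pi_j$ and $\Pi$ be the monic polynomials with the zeros of $p_{n_j}(\cdot/\tau_{n_j})$ and of the sine in this disc. Then $\Pi_j\to\Pi$. On the disc,
$$\frac{\Pi_j(z)\sin\pi(z-\phi)}{\Pi(z)\,p_{n_j}(z/\tau_{n_j})}=\pm e^{\psi_j(z)},$$
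with $\psi_j$ analytic and real on the real diameter. Replace $\psi_j$ by a Taylor polynomial within $1/j$ of it on $|z|\le R/2$. A diagonal argument in $R$ gives $\Gamma_j$.

Choose a real matrix $T_j$ with first column $v_{n_j}$ and $\det T_j>0$. By (2.2),
$$\Gamma_j(z)\,Y(n_j,z/\tau_{n_j})\,T_j=(A_j(z),B_j(z)),$$
where $m_j=B_j/A_j$ is a Herglotz function. Adjust the second column of $T_j$ so that $m_j(i)=i$.

The Herglotz representation gives $|m_j(z)|\le C_R/|\operatorname{Im}z|$ for $|z|\le R$. So $(z^2-R^2)B_j(z)$ is uniformly bounded on $|z|=R$. By the maximum principle, $(B_j)$ is a normal family. Pass to a subsequence along which it converges.

### Step 2: a limiting canonical system

For $t\ge n_j$, the row $\Gamma_j(z)Y(t,z/\tau_{n_j})T_j$ solves (2.1) with Hamiltonian
$$\tau_{n_j}^{-1}(\det T_j)\,T_j^{-1}H(t)\,(T_j^{-1})^T.$$
Its kernel is $\tau_{n_j}^{-1}(\det T_j)[\Gamma_j]D_{1/\tau_{n_j}}K_t$.

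This Hamiltonian has rank one, and its trace has infinite integral by (2.2). Reparametrize by $t=t_j(u)$, $u\in[0,\infty)$, so that $t_j(0)=n_j$ and the trace equals one. We obtain solutions $Y_j(u,z)$ with Hamiltonians $H_j(u)=e_{\alpha_j(u)}e_{\alpha_j(u)}^T$. By (2.2),
$$Y_j(u,z)e_{\alpha_j(u)}\ \text{ is a nonzero multiple of }\ \Gamma_j(z)\,p_{\lfloor t_j(u)\rfloor}(z/\tau_{n_j}). \tag{5.2}$$

Pass to a subsequence such that $H_j\to H_\infty$ weak-$*$ in $L^\infty$. By Gronwall's inequality and Arzelà–Ascoli, $Y_j\to Y_\infty$ locally uniformly in $(u,z)$, where $Y_\infty$ solves (2.1) with $H_\infty$. Its initial value is
$$Y_\infty(0,z)=\sin\pi(z-\phi)\cdot(1,m(z)), \tag{5.3}$$
where $m$ is Herglotz and $m(i)=i$. By (F1), every $M_u:=K_{Y_\infty(u)}$ is a de Branges kernel. The entries of $Y_\infty(u,\cdot)$ are of bounded type in $\mathbb C_+$, because this holds for (5.3) and for the transfer matrix.

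Let $\Sigma\subset[0,\infty)\times\mathbb R/\pi\mathbb Z$ be the set of all subsequential limits of sequences $(u_j,\alpha_j(u_j))$. It is closed, and its fibre over each $u$ is nonempty. We claim that
$$(u,\alpha)\in\Sigma\quad\Longrightarrow\quad Y_\infty(u,\cdot)e_\alpha\in V_s\setminus\{0\}\ \text{ for some }s\ge1. \tag{5.4}$$

Let $(u_j,\alpha_j(u_j))\to(u,\alpha)$ along a subsequence, and put $k_j=\lfloor t_j(u_j)\rfloor$. By (5.1) we may assume $\tau_{k_j}/\tau_{n_j}\to s\in[1,\infty]$. The function $Y_\infty(u,\cdot)e_\alpha$ is nonzero, because $M_u\ne0$. Up to sign, it is the limit of the functions (5.2) at $u_j$.

If $s=\infty$, these functions have unboundedly many zeros in $[-1,1]$, which is impossible. So $s<\infty$. By (1.2) and Hurwitz's theorem, the limit has the same zeros, with multiplicity, as some $\sin\pi(sz-\phi')$. Krein's theorem shows that their quotient is constant. This proves (5.4), with $s=\lim\tau_{k_j}/\tau_{n_j}$.

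### Step 3: some $M_u$ is a multiple of a sine kernel

Suppose, to the contrary, that
$$\mathcal A(M_u)\ne V_s\quad\text{for all }u\ge0,\ s>0. \tag{5.5}$$

*(a) Each fibre of $\Sigma$ is a single point.* Two different angles would give independent elements of $\mathcal A(M_u)$ lying in some $V_s$ and $V_{s'}$. Their ratio and its reciprocal are, up to sign, Herglotz functions. So both are $O(y)$ at $iy$ as $y\to\infty$. This forces $s=s'$, contrary to (5.5).

Thus $\Sigma$ is the graph of a continuous function, which we lift to $\alpha:[0,\infty)\to\mathbb R$. We have $\alpha_j(u)\to\alpha(u)$ modulo $\pi$ for each $u$. Hence $H_\infty=e_\alpha e_\alpha^T$ almost everywhere. Put $F_u=Y_\infty(u,\cdot)e_{\alpha(u)}$.

*(b) $F_u\in V_1$ for all $u$.* Since $\det H_\infty=0$, the transfer matrices have exponential type zero. By (5.3), $|F_u(iy)|\le e^{(\pi+o(1))y}$. So $s=1$ in (5.4).

*(c) $\alpha$ is constant.* Otherwise let $[0,u_0]$ be the largest initial interval on which it is constant, possibly with $u_0=0$. Put
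$$\delta(u)=\alpha(u)-\alpha(u_0),\qquad G=Y_\infty(u_0,\cdot)e_{\alpha(u_0)+\pi/2}.$$
Integrating (2.1) gives
$$F_u=F_{u_0}\cos\delta(u)+G\sin\delta(u)+z\int_{u_0}^uF_v\,\sin\big(\delta(u)-\delta(v)\big)\,dv .$$
Let $u\downarrow u_0$ through points where $|\delta(u)|=\max_{[u_0,u]}|\delta|>0$. The last term is then $O((u-u_0)|\delta(u)|)$, locally uniformly in $z$. Hence
$$G=\lim\frac{F_u-F_{u_0}\cos\delta(u)}{\sin\delta(u)}.$$
Since $V_1$ is finite-dimensional, $G\in V_1$. So $\mathcal A(M_{u_0})=V_1$, contrary to (5.5).

*(d) A constant $\alpha$ is also impossible.* In that case (2.1) shows that $F_u=F\in V_1$ is independent of $u$, and
$$M_u=M_0+u[F].$$
Let $x_0$ be a zero of $F$, let $x\in\{x_0,x_0+1\}$, and put $y=x+\frac1{10}$. As $u\to\infty$, we have $u^{-1}M_u(\cdot,y)\to F(y)F\ne0$. Fix $u$ so large that $M_u(\cdot,y)$ has a zero in $|z-x|<\frac1{10}$, for both choices of $x$.

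For large $j$, the function $K_{t_j(u)}(\cdot/\tau_{n_j},y/\tau_{n_j})$ then has a zero in the same disc, and this zero is real. By Lemma 7, for every $N\ge t_j(u)$,
$$p_N(\cdot/\tau_{n_j})\ \text{ has a zero within }\tfrac1{10}\text{ of each of }x_0\text{ and }x_0+1. \tag{5.6}$$

By (b) and the proof of (5.4), $\tau_{\lfloor t_j(u)\rfloor}/\tau_{n_j}\to1$. Since $\tau_n\to\infty$ and $\tau_{n+1}/\tau_n\to1$, there are integers $N_j\ge t_j(u)$ with $\tau_{N_j}/\tau_{n_j}\to\frac32$. By (1.2), along a subsequence the zeros of $p_{N_j}(\cdot/\tau_{n_j})$ converge to a progression of step $\frac23$. No two of its points are at a distance in $[\frac45,\frac65]$. This contradicts (5.6).

So (5.5) is false, and $M_u=cS_s$ for some $u\ge0$ and $c,s>0$. By (F2), $M_0=cS_{s'}$ for some $s'>0$. By (5.3), $s'=1$.

We have shown that every subsequence has a further subsequence along which $D_{1/\tau_n}K_n$ converges to $S_1$ up to gauges. Locally uniform convergence is metrizable. So there are gauges $\Gamma_n$, now indexed by all $n$, such that
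$$\widehat K_{n,n}\to S_1,\qquad\text{where}\quad\widehat K_{n,t}:=[\Gamma_n]\,D_{1/\tau_n}K_t. \tag{5.7}$$

### Step 4: removing the gauge

For large $n$, let $m=m(n)$ be the largest index below $n$ with $\tau_m\le\tau_n/2$. Then $m\to\infty$, and $d_n:=\tau_m/\tau_n\to\frac12$ by (5.1). With $G_n(z)=\Gamma_n(z)/\Gamma_m(d_nz)$, we have
$$\widehat K_{n,m}=[G_n]\,D_{d_n}\widehat K_{m,m},\qquad D_{d_n}\widehat K_{m,m}\to2S_{1/2}. \tag{5.8}$$
In particular, the zeros of $\widehat K_{n,m}(\cdot,0)$ converge to $2\mathbb Z\setminus\{0\}$.

We claim that $\widehat K_{n,m}\to S_{1/2}$. By (F3), the sequence is precompact and its limit points have the form $S_s$ with $0\le s\le1$. If $s>0$, the zeros force $s=\frac12$.

Suppose $s=0$ along a subsequence. By (F3), choose $t_n\le n$ with $\widehat K_{n,t_n}\to S_{1/4}$. Then $t_n>m$ eventually along that subsequence. By Lemma 7, the function $(z+1)\widehat K_{n,t_n}(z,-1)$ has a zero in $[0,\frac52]$. Its limit $\pi^{-1}\sin\frac\pi4(z+1)$ has none there. This contradiction proves the claim.

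Now restrict (5.8) to the diagonal. We get $|G_n|^2\to\frac12$ locally uniformly, and hence $G_n'/G_n\to0$. Fix $R$ and put $\eta_n=\max_{|z|\le R}|\Gamma_n'/\Gamma_n|$. Since $d_n\le\frac12$,
$$\eta_n\le\tfrac12\,\eta_{m(n)}+o(1).$$
Since $m(n)<n$, induction shows that $(\eta_n)$ is bounded. Since $m(n)\to\infty$, we get $\limsup\eta_n\le\frac12\limsup\eta_n$. So $\eta_n\to0$ for every $R$, which gives $\Gamma_n/\Gamma_n(0)\to1$. By (5.7),
$$L_n=[\Gamma_n(0)/\Gamma_n]\ \widehat K_{n,n}\big/\widehat K_{n,n}(0,0)\to S_1 .$$

### Step 5: the equivalences

We have proved that (1.2) implies $L_n\to S_1$. The reverse implication is the Freud–Levin theorem.

Suppose $L_n\to S_1$ at some scale. The $q$-Bessel kernels have order zero, so Theorem 2(i) gives (1.1) and $\tau_n\sim h(\kappa_n)\to\infty$. Since $\mathscr C(S_1)=\{xD_xS_1:0\le x\le1\}$, formula (3.3) shows that $h$ has index one. By [ELW, Theorem 1.3], the unique tangent measure is Lebesgue measure. The same theorem gives the implication from statement 3 to statement 2. ∎

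## 6. Proof of Corollary 4

Put $\varepsilon_k=|a_k-1|+|b_k|$. By (1.3), $\varepsilon_k\to0$, so $\mu$ has compact support. We verify (1.2) with Prüfer variables.

Let $x=2\cos\omega$, with $\omega$ in a compact interval $I\subset(0,\pi)$. The recurrence is
$$\binom{p_k}{a_kp_{k-1}}=\begin{pmatrix}(x-b_k)/a_k&-1/a_k\\ a_k&0\end{pmatrix}\binom{p_{k-1}}{a_{k-1}p_{k-2}}.$$
Let $\theta_k(\omega)$ be a smooth argument of $\zeta_k=p_k(x)-e^{-i\omega}a_kp_{k-1}(x)\ne0$. Then $p_n(x)=0$ exactly when $\theta_{n+1}\in\pi\mathbb Z$.

If $\varepsilon_k=0$, then $\zeta_k=e^{i\omega}\zeta_{k-1}$. In general, the matrix above and its $\omega$-derivative differ from the free ones by $O(\varepsilon_k)$. So for large $k$,
$$\theta_k=\theta_{k-1}+\omega+\chi_k(\theta_{k-1},\omega)\pmod{2\pi},\qquad|\nabla\chi_k|\le C\varepsilon_k .$$
Therefore $|\theta_k'-\theta_{k-1}'-1|\le C\varepsilon_k(1+|\theta_{k-1}'|)$.

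Put $\Lambda_n=\max_{1\le k\le n}\sup_I(1+|\theta_k'|)/k$. Summing and using (1.3), we get
$$\sup_I|\theta_n'-n|\le C'+C\Lambda_n\sum_{k\le n}k\varepsilon_k=C'+o(n)\Lambda_n .$$
This gives $\Lambda_n\le C''+\frac12\Lambda_n$, so $\Lambda_n$ is bounded. Hence $\theta_n'/n\to1$ uniformly on $I$.

Consecutive zeros near $\xi$ are therefore $(\pi+o(1))/n$ apart in $\omega$. Since $|dx/d\omega|=\sqrt{4-x^2}$, condition (1.2) holds with $\tau_n=n/(\pi\sqrt{4-\xi^2})$. Theorem 3 completes the proof. ∎
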